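\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sr}{\mathsf{r}}
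\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\dv}{\operatorname{div}_v}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Existence, stability and elastic limit of clustered cooling states
for the inelastic Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a freely cooling gas of {\it inelastic hard spheres} with constant restitution coefficient $\alpha$, in a channel with specular walls, of fixed width and of length $L/\sqrt{1-\alpha^2}$. For every $L$ above an explicit critical value, and for $\alpha$ close to $1$, we construct a non-negative self-similar solution of the Boltzmann equation which is {\it not} homogeneous in space. Its density contrast is arbitrarily large for large $L$. We prove that it is asymptotically stable under small three-dimensional perturbations with the same mass, and that in the elastic limit it converges to the clustered state found by Meerson, Fouxon and Vilenkin in granular hydrodynamics. Thus the self-similar profile is not unique once space dependence is allowed, and for an open set of initial data the gas stays clustered forever and obeys Haff's law with a constant larger than the homogeneous one.
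\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020)}: 35Q20, 76P05, 76T25, 82C40.

\noindent\textbf{Keywords}: Inelastic Boltzmann equation; hard spheres; clustering; self-similar solution; non-uniqueness; stability; Haff's law; elastic limit; spectrum.

\tableofcontents

\section{Introduction}

\subsection{The model and main result}

The density $F(t,X,v)\ge0$ of a dilute granular gas in the channel $\Omega=(0,\ell)\times(0,b)^2$ solves
\begin{equation}\label{Bol}
\partial_tF+v\cdot\nabla_XF=Q_\alpha(F,F),\qquad X\in\Omega,\quad v\in\R^3,
\end{equation}
with specular reflection on $\partial\Omega$. We use the symmetric form of the hard-sphere collision operator,
\begin{equation}\label{defQ}
\int Q_\alpha(g,h)\,\psi\,dv=\frac12\iiint g(v_*)\,h(v)\,|v-v_*|\,\big(\psi(v')+\psi(v'_*)-\psi(v)-\psi(v_*)\big)\,d\sigma\,dv\,dv_*,
\end{equation}
where $d\sigma$ is the uniform probability on $\mathbb S^2$ and
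\[
v'-v=v_*-v_*'=\frac{1+\alpha}4\,\big(|v-v_*|\,\sigma-(v-v_*)\big).
\]
The primed terms define the gain part $Q^+_\alpha$, so that
\[
2Q_\alpha(g,h)=2Q^+_\alpha(g,h)-g\,\nu(h)-h\,\nu(g),\qquad \nu(g)=|\cdot|*g .
\]
Collisions conserve mass and momentum. With $\eps:=\sqrt{1-\alpha^2}$, the loss of energy is
\begin{equation}\label{defD}
\int Q_\alpha(g,h)\,\frac{|v|^2}2\,dv=-\eps^2D(g,h),\qquad D(g,h)=\frac1{16}\iint g(v_*)\,h(v)\,|v-v_*|^3\,dv\,dv_* .
\end{equation}
The mean density is normalized to $1$, so lengths are measured in mean free paths. As usual in a box, we express the boundary condition by reflecting $F$ across the walls. Then $F$ solves \eqref{Bol} on a torus with periods $(2\ell,2b,2b)$ and is invariant under each of the three maps $(X_i,v_i)\mapsto(-X_i,-v_i)$. We call such functions {\it symmetric}.

A {\it cooling state} is a solution of the form $(1+\eps^2t)^3\,G(X,(1+\eps^2t)v)$. The constant in front of $t$ can be changed by dilating the profile $G$. Mischler and Mouhot proved that a profile independent of $X$ exists \cite{MM06}. They also proved that, for $\alpha$ close to $1$, it is unique and attractive among homogeneous distributions \cite{MMself}. Granular gases in large containers are however observed to form clusters \cite{GZ}. This raises the question whether \eqref{Bol} has inhomogeneous cooling states, and whether they can describe the long-time behaviour. We answer both parts affirmatively.

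\begin{theo}\label{th:short}
Let $b>0$ and $L>L_c$, where $L_c$ is defined in \eqref{defLc}. If $\alpha<1$ is close enough to $1$ and $\ell=L/\eps$, then \eqref{Bol} has a non-negative, asymptotically stable cooling state with non-constant density. The ratio between the maximum and the minimum of this density can be made arbitrarily large by the choice of $L$.
\end{theo}

The precise statement is Theorem~\ref{th:main}.

\subsection{Rescaled variables and elastic limit $\alpha\to1$}\label{sec:scaling}

We put
\begin{equation}\label{scaling}
F(t,X,v)=(1+\eps^2t)^3\,g\big(s,x,y,(1+\eps^2t)v\big),\qquad s=\frac{\log(1+\eps^2t)}{\eps^2},
\end{equation}
with $x=\eps X_1$ and $y=(X_2,X_3)$. Then $(x,y)\in\T:=(\R/2L\Z)\times(\R/2b\Z)^2$, and \eqref{Bol} becomes
\begin{equation}\label{eqg}
\partial_sg=\NN_\eps(g):=Q_\alpha(g,g)-\TT_\eps g,\qquad
\TT_\eps g:=\eps\,v_1\partial_xg+(v_2,v_3)\cdot\nabla_yg+\eps^2\dv(vg).
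\end{equation}
Cooling states are the stationary solutions of \eqref{eqg}.

For $\mm=(\rho,u,\theta)$, let $M_\mm$ be the Maxwellian with density $\rho$, mean velocity $(u,0,0)$ and temperature $\theta$, and let $\sL_\mm=2Q_1(M_\mm,\cdot)$. For $\eps=0$, every local Maxwellian $M_{\mm(x)}$ is a stationary solution. The limit profile is selected by the balance of momentum, divided by $\eps$, and by the balance of energy, divided by $\eps^2$. For a gas at rest these give formally
\begin{equation}\label{limit}
\rho\,\theta=p\ \hbox{ (a constant)},\qquad
\HH(\rho,\theta):=\kappa\,(\sqrt\theta\,\theta_x)_x+3\rho\theta-c_0\,\rho^2\theta^{3/2}=0 .
\end{equation}
Here $c_0=2/\sqrt\pi$, and $\kappa>0$ is the elastic heat conductivity at unit temperature, see \eqref{defkappa}. Define
\begin{equation}\label{defLc}
L_c:=\pi\sqrt{2\kappa/c_0},\qquad \Lambda:=\pi L/L_c,\qquad \zeta:=\frac\pi{L_c}\int_0^x\rho .
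\end{equation}
Derivatives in the mass coordinate $\zeta\in\R/2\Lambda\Z$ are denoted by primes. For any positive $(\rho,\theta)$, whether or not $p=\rho\theta$ is constant, we have
\begin{equation}\label{Hmass}
\HH(\rho,\theta)/\rho=c_0\,\big[(p\,(\sqrt\theta)')'-p\sqrt\theta\,\big]+3\theta .
\end{equation}
With $\sqrt\theta=a\,w$ and $a=c_0p/3$, the system \eqref{limit} therefore reduces, as in \cite{MFV}, to
\begin{equation}\label{eqw}
w''=w-w^2 .
\end{equation}

If $L>L_c$, we let $w$ be the positive, even, $2\Lambda$-periodic solution of \eqref{eqw} which is strictly decreasing on $(0,\Lambda)$; see Lemma~\ref{lem:w}. If $L<L_c$, we let $w\equiv1$. The normalization of the mass then gives
\begin{equation}\label{profile}
\varpi:=\frac1\Lambda\int_0^\Lambda w^2,\qquad
\rho=\frac\varpi{w^2},\qquad p=\frac{9\pi}{4\varpi},\qquad\theta=\frac p\rho,\qquad
x=\frac{L_c}{\pi\varpi}\int_0^\zeta w^2 .
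\end{equation}
From now on $\rho,\theta,p$ denote these quantities, and $M(x,v)$ is the local Maxwellian with parameters $\bar\mm=(\rho,0,\theta)$.

\subsection{Physical and mathematical motivation}

We refer to \cite{Vil,CHMR} for surveys. The $t^{-2}$ law for the temperature is due to Haff \cite{Haff}. The clustering instability was described in \cite{GZ,McN}. The work closest to ours is that of Meerson, Fouxon and Vilenkin \cite{MFV}, who discovered the profiles \eqref{eqw}--\eqref{profile} as solutions of the granular Navier--Stokes equations in a narrow channel. They argued, analytically and numerically, that these profiles attract the solutions of a reduced equation from which sound waves have been eliminated. The channel geometry and the use of the mass coordinate come from their paper. It does not treat the kinetic equation.

For the kinetic equation, the stability theorems we know of concern homogeneous states. Homogeneous perturbations are treated in \cite{MMself} for the cooling gas and in \cite{MMdiff} for the diffusively heated gas. Tristani \cite{Tri} treats inhomogeneous perturbations of the heated gas. Alonso, Lods and Tristani \cite{ALT} prove the stability of the homogeneous cooling state on a large cubic torus of side $\ell$ when $(1-\alpha)\ell^2$ is small enough, and they derive an incompressible limit system. Here $(1-\alpha)\ell^2$ is not small and the density varies by a factor of any size. To our knowledge, no spatially periodic inhomogeneous cooling state of \eqref{Bol} had been constructed before.

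\subsection{Notation}

We write $\la v\ra=(1+|v|^2)^{1/2}$ and $L^1_r=L^1(\la v\ra^r dv)$, and $\Ss$ is the Schwartz space in $v$. The torus $\T$ carries its normalized measure, and $\mass(f)=\int_\T\int_{\R^3}f$. An exponent $q\ge3$, depending on $L$ and $b$, is fixed in Lemma~\ref{lem:kernel}. We set
\[
E=\{f\in L^1_q(\R^3;H^2(\T))\hbox{ symmetric}\},\qquad
E_1=\{f\in L^1_{q+1}(\R^3;H^2(\T))\hbox{ symmetric}\}.
\]
In the linear theory functions are complex-valued.

We denote by $\Pi_\mm$ the orthogonal projection of $L^2(M_\mm^{-1})$ onto $\operatorname{span}\{1,v,|v|^2\}M_\mm$, extended to $L^1_2$, and we put $\Pi^\perp_\mm=\mathrm{Id}-\Pi_\mm$. The condition $\Pi_\mm h=0$ means that $h$ has zero mass, momentum and energy, so it does not depend on $\mm$. The inverse $\sL_\mm^{-1}$ is taken on this subspace (Corollary~\ref{cor:smooth}). The index is omitted when $\mm=\bar\mm(x)$.

Constants $C$ depend only on $L$ and $b$. We always assume that $\eps$ is small in terms of $L$ and $b$.

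\subsection{Summary of the results}

\begin{theo}\label{th:main}
Let $b>0$ and $L>0$, $L\ne L_c$. There are $\eps_*,\gamma,C>0$ such that the following holds for $0<\eps\le\eps_*$.
\begin{itemize}
\item[(i)] Equation \eqref{eqg} has a stationary solution $0\le G_\eps\in E_1$ of mass $1$, independent of $y$, with
\begin{equation}\label{expansion}
\big\|G_\eps-M-\eps\,\sL^{-1}(v_1\partial_xM)\big\|_{E_1}\le C\eps^2 .
\end{equation}
No other stationary solution of mass $1$ lies within distance $\eps^5$ of it in $E_1$. It is independent of $x$ if and only if $L<L_c$.

\item[(ii)] Let $0\le g_{\rm in}\in E$ have mass $1$ and satisfy $\|g_{\rm in}-G_\eps\|_E\le\eps^{11}$. Then \eqref{eqg} has a unique solution $g\in C([0,\infty);E)\cap L^1_{\rm loc}([0,\infty);E_1)$ with this initial datum. It is non-negative, and
\begin{equation}\label{decay}
\|g(s)-G_\eps\|_E\le C\eps^{-5}\,e^{-\gamma\eps^2s}\,\|g_{\rm in}-G_\eps\|_E .
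\end{equation}

\item[(iii)] For the corresponding solution $F$ of \eqref{Bol} we have, uniformly in $X$,
\[
\lim_{t\to\infty}\int F\,dv=\rho(\eps X_1)+O(\eps^2),\qquad
\lim_{t\to\infty}\,(1-\alpha^2)^2\,t^2\int F\,\frac{|v|^2}3\,dv=\frac{9\pi}{4\varpi}+O(\eps^2).
\]
If $L<L_c$, then $\rho\equiv\varpi=1$. If $L>L_c$, then
\[
\varpi<1,\qquad \varpi\le\frac{3L_c}{2L},\qquad \min\rho\le\varpi,\qquad\max\rho\ge\frac1\varpi .
\]

\item[(iv)] If $L>JL_c$ with $J\in\mathbb N$, then \eqref{eqg} has at least $2J+1$ non-negative symmetric stationary solutions of mass $1$ which are independent of $y$.
\end{itemize}
\end{theo}

\begin{rem}\rm
1) In (ii), no symmetry is imposed on the datum inside the channel. Only the regularity of its reflected extension is required.

2) The profiles do not depend on $y$. They are therefore also cooling states in a box of any width, and on a cubic torus. Stability is claimed only for fixed width. In a wide container shear modes are present, and we do not expect it.

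3) The stability is local. We do not prove a kinetic version of the global attraction predicted in \cite{MFV}. Two steps of the proof use compactness, so $\eps_*$ and $\gamma$ are not explicit.
\end{rem}

\subsection{Method of proof and plan of the paper}

The guiding idea is that of Mischler and Mouhot \cite{MMdiff,MMself}. One scales the forcing so that it compensates the inelastic loss. One inverts the elastic linearized operator transversally to its kernel. Along the kernel, one divides the balance laws by the small parameter and obtains a non-degenerate problem. In their work the relevant kernel is the energy line, and the reduced problem is an algebraic equation for one temperature. Here the kernel consists of all hydrodynamic fields, and the reduced problem is a compressible Navier--Stokes system at low Mach number.

Section~\ref{sec:fluid} deals with this system. Its sound waves are amplified by the drift term at the same order as they are damped, so their stability has to be computed. It follows from the bound $w<2$.

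In Section~\ref{sec:exp} we build an approximate profile by a truncated Hilbert expansion, as in \cite{Caf,ELM} for elastic collisions.

Section~\ref{sec:spec} contains the main estimate. Gaussian weights are not suitable for inelastic collisions, so the usual energy method is not available. We freeze the coefficients instead, and show that a solution of the resolvent equation is concentrated at frequencies small compared with $1/\eps$. There it solves the fluid system up to small errors. The decomposition around a local Maxwellian is that of \cite{LYY}. The splitting of the operator in weighted $L^1$ spaces follows \cite{Mou,GMM,Tri}. Decay of the semigroup is deduced by a Plancherel argument of Gearhart--Pr\"uss type, applied to finitely many velocity averages.

Section~\ref{sec:nl} contains the nonlinear arguments. The appendices gather the estimates on the collision operator, the Gaussian computations and the proof of non-negativity.

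\section{Estimates on the limit profiles}\label{sec:fluid}

\subsection{Non-degeneracy of the profiles}

Let $\Aa=-\partial_\zeta^2+1-2w$, acting on even $2\Lambda$-periodic functions, that is, with Neumann conditions on $(0,\Lambda)$. Let $\beta_0<\beta_1<\dots$ be the eigenvalues of the Sturm--Liouville problem $\Aa\phi=\beta\,w\,\phi$. Its eigenfunctions $\phi_j$ form an orthogonal basis of the even functions of $L^2(w\,d\zeta)$. Since
\begin{equation}\label{Aw}
\Aa w=-w^2
\end{equation}
and $w>0$, we have $\beta_0=-1$ and $\phi_0=w$.

\begin{lem}\label{lem:w}
For $\Lambda>\pi$, equation \eqref{eqw} has exactly one positive, even, $2\Lambda$-periodic solution which is strictly decreasing on $(0,\Lambda)$. It satisfies
\[
1<\max w<3/2,\qquad \min w\le\varpi<1,\qquad\varpi\le3\pi/(2\Lambda).
\]
For this solution, and also for $w\equiv1$ when $\Lambda<\pi$, we have $\beta_1>0$. In particular $\Aa$ is invertible.
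\end{lem}

These are the cnoidal waves, whose spectral theory is classical. We include a direct proof.

\begin{proof}[Proof of Lemma \ref{lem:w}]
For $w\equiv1$ we have $\beta_1=\pi^2/\Lambda^2-1$. The non-constant periodic orbits of \eqref{eqw} are parametrized by their maximum $w(0)=w_+\in(1,3/2)$. They satisfy
\[
(w')^2=w^2-\tfrac23w^3-e=\tfrac23(w_+-w)(w-w_-)(w-w_3),\qquad e\in(0,\tfrac13),\quad w_3<0<w_-<1 .
\]
The half-period $\Lambda(w_+)$ is smooth. It tends to $\pi$ at the centre ($w_+\to1$) and to $\infty$ at the homoclinic orbit ($w_+\to3/2$).

\smallskip\noindent{\it Step 1. The sign of $\beta_1$.}
Suppose that $\beta:=\beta_1\le0$. The function $\phi=\phi_1$ changes sign exactly once on $(0,\Lambda)$, at a point where $w=w_0>0$, say. Since $w$ is monotone, we may assume that $(w-w_0)\phi\ge0$. Put
\[
I_k=\int_0^\Lambda w^k\phi,\qquad J_k=\int_0^\Lambda w^k(w-w_0)\phi=I_{k+1}-w_0I_k>0 .
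\]
We integrate against $\phi$ the identities
\[
\Aa1=1-2w,\qquad\Aa w=-w^2,\qquad\Aa w^2=2e-3w^2+\tfrac43w^3 .
\]
As $\beta>-1$, this gives
\[
I_0=(2+\beta)I_1,\qquad I_2=0,\qquad(\tfrac43-\beta)I_3=-2eI_0 .
\]
Since $J_1=-w_0I_1>0$, we can normalize $I_1=-1$. Then
\[
J_0\le2w_0-1,\qquad J_1=w_0,\qquad J_2=\frac{2e(2+\beta)}{4/3-\beta}\le3e<1 .
\]
By the Cauchy--Schwarz inequality, $w_0^2\le J_0J_2<2w_0-1$, which is impossible.

\smallskip\noindent{\it Step 2. Existence and uniqueness.}
The function $\psi=\partial w/\partial w_+$ solves $\Aa\psi=0$, with $\psi(0)=1$, $\psi'(0)=0$ and $\psi'(\Lambda)=-w''(\Lambda)\,d\Lambda/dw_+$. By Step 1, $0$ is not a Neumann eigenvalue, so $d\Lambda/dw_+\ne0$. Hence $w_+\mapsto\Lambda$ is a bijection onto $(\pi,\infty)$.

\smallskip\noindent{\it Step 3. Bounds.}
Integrating \eqref{eqw} shows that $\varpi$ is also the mean of $w$. Thus $\min w\le\varpi<\sqrt\varpi$. Moreover, using $w-w_3\ge w$ and $w\le3/2$,
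\[
\Lambda\varpi=\int_{w_-}^{w_+}\frac{w\,dw}{|w'|}\le\frac32\int_{w_-}^{w_+}\frac{dw}{\sqrt{(w_+-w)(w-w_-)}}=\frac{3\pi}2 .\qedhere
\]
\end{proof}

\subsection{Linearization in the mass coordinate}

A perturbation $\nn=(n,u,\vartheta)(x)$ of $\bar\mm$ is called {\it admissible} if $n,\vartheta$ are even, $u$ is odd and $\int n\,dx=0$. We associate with it the odd periodic displacement $d=-\rho^{-1}\int_0^xn$, the pressure perturbation $\dot p=\theta n+\rho\vartheta$, and
\begin{equation}\label{lagr}
V=d_x,\qquad U=\frac ua,\qquad T=\frac{\vartheta+d\,\theta_x}\theta,\qquad P=T-V=\frac{\dot p}p .
\end{equation}
We regard these as functions of $\zeta$. In every $H^j$, $j\ge0$, the map $\nn\mapsto Z=(V,U,T)$ is an isomorphism onto the triples with $V,T$ even, $U$ odd and
\begin{equation}\label{constr}
\int w^2\,V\,d\zeta=0 .
\end{equation}
Its inverse is obtained from $d=\int_0^xV\,dx$ and $n=-(\rho d)_x$.

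The relative variations of $\theta$ and of the pressure at fixed mass coordinate are $T$ and $P$. Since $\HH(\rho,\theta)=0$, the first variation of $\HH/\rho$ is the same at fixed $x$ and at fixed $\zeta$. Hence \eqref{Hmass} gives
\begin{equation}\label{DH}
D\HH\,(n,\vartheta)=3a^2\rho\,\JJ(T,P),\qquad\JJ(T,P):=-\Aa(wT/2)+(Pw')'-Pw .
\end{equation}
If $P$ is constant, then by \eqref{eqw} and \eqref{Aw},
\begin{equation}\label{defY}
\JJ(T,P)=-\Aa Y,\qquad\int w^2(T-P)=2\int wY+P\int w^2,\qquad Y:=w\,(T/2-P).
\end{equation}

\begin{lem}\label{lem:steady}
Given smooth functions $R_1$ odd and $R_2$ even, there is a unique smooth even pair $(n,\vartheta)$ with $\int n=0$, $\dot p_x=R_1$ and $D\HH(n,\vartheta)=R_2$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:steady}]
The first equation says that $P=P_1+P_0$, with $P_1$ known and $P_0$ an unknown constant. The second one prescribes $\Aa Y$ for $Y=w(T/2-P_0)$, and so determines $Y$. Finally \eqref{constr} reads $2\int wY+P_0\int w^2=\int w^2P_1$, which determines $P_0$.
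\end{proof}

\subsection{Uniform estimate on the linearized fluid system}

\begin{prop}\label{prop:fluid}
There is $\gamma\in(0,1/2)$ with the following property. Let $\re z\ge-2\gamma\eps^2$, and let $\nn\in H^2$ be admissible and solve
\begin{equation}\label{NS}
\left\{\begin{aligned}
&z\,n+\eps\,(\rho u)_x=0,\\
&z\,\rho u+\eps\,\dot p_x=\eps^2\big[\rho u+\mu\,(\sqrt\theta\,u_x)_x+R_1\big],\\
&\tfrac32z\,\dot p+\tfrac52\eps\,p\,u_x=\eps^2\big[D\HH(n,\vartheta)+R_2\big],
\end{aligned}\right.
\end{equation}
where $\mu>0$ is defined in \eqref{defkappa}. Then
\[
\|\nn\|_{H^1}\le C\,\big(\|(R_1,R_2)\|_{H^{-1}}+\eps\,\|\nn\|_{H^2}\big).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:fluid}]
By parity, the first equation integrates to $z\,d=\eps u$. We have $\partial_x=b_0w^{-2}\partial_\zeta$ for a constant $b_0>0$, and $p/\rho=a^2w^2$. Put $\lambda=z/\eps^2$ and $c=ab_0/\eps$. Dividing the second equation by $\eps^2a\rho$ and the third by $\eps^2a^2\rho$, we obtain
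\begin{align}
\lambda\,w^2V&=c\,U',\label{L1}\\
\lambda\,U+c\,P'&=U+\mu_1\,(U'/w)'+\tilde R_1,\label{L2}\\
\tfrac32\lambda\,w^2T+c\,U'&=3\,\JJ(T,P)+\tilde R_2,\label{L3}
\end{align}
where $\mu_1>0$ is a constant and $\tilde R_i=R_i/(a^i\rho)$.

If the proposition fails, there is a sequence of solutions along which
\[
c\to\infty,\qquad\liminf\re\lambda\ge0,\qquad\|Z\|_{H^1}=1,\qquad\|\tilde R\|_{H^{-1}}+c^{-1}\|Z\|_{H^2}\to0 .
\]
We extract subsequences freely. We may assume that $Z\to Z_\infty$ weakly in $H^1$ and strongly in $L^2$.

\smallskip\noindent{\it Step 1. Energy identity.}
We multiply the three equations by $\bar V$, $\bar U$, $\bar T$, integrate, add and take real parts. The terms containing $c$ cancel because $P=T-V$. We are left with
\begin{equation}\label{energy}
\re\lambda\int\Big(w^2|V|^2+|U|^2+\tfrac32w^2|T|^2\Big)+\int\Big(\frac{\mu_1}w|U'|^2+\tfrac32w|T'|^2\Big)=\int|U|^2+3\Rr(T,P)+o(1),
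\end{equation}
where
\[
\Rr(T,P)=\re\int\Big[-(T/2+P)\,w'\,\bar T'+(w^2-w/2)|T|^2-wP\bar T\Big].
\]
The right-hand side of \eqref{energy} converges to its value at $Z_\infty$.

\smallskip\noindent{\it Step 2. The limit is not zero.}
Suppose that $Z_\infty=0$. Then \eqref{energy} gives $U',T'\to0$ in $L^2$. To control $V'$ we use the cross term of \cite{MN}. Testing \eqref{L2} against $c^{-1}(w^2\bar V)'$ gives
\[
\int P'\,(w^2\bar V)'=\frac\lambda c\int U'\,w^2\bar V+O\big(c^{-1}\|V\|_{H^2}\big).
\]
By \eqref{L1}, the first term on the right has modulus at most $\|U'\|_{L^2}^2$. The left-hand side equals $-\int w^2|V'|^2+o(1)$. Hence $V'\to0$ in $L^2$, which contradicts $\|Z\|_{H^1}=1$.

So $Z_\infty\neq0$. By \eqref{energy}, $\re\lambda$ is bounded. By \eqref{L1}--\eqref{L3}, $(\lambda/c)Z$ is bounded in $H^{-1}$, so $\lambda/c$ is bounded. Thus $\lambda/c\to i\omega$ with $\omega\in\R$. From now on $V,U,T,P$ denote the limits. They satisfy
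\begin{equation}\label{acoustic}
i\omega\,w^2V=U',\qquad i\omega\,U=-P',\qquad\tfrac32i\omega\,w^2T=-U' .
\end{equation}

\smallskip\noindent{\it Step 3. Sound waves: $\omega\neq0$.}
By \eqref{acoustic}, $V=-3T/2$ and $P=5T/2$. Moreover $i\omega\int|U|^2=\int P\bar U'=-i\omega\int w^2P\bar V$, so
\[
\int|U|^2=\frac{15}4\int w^2|T|^2 .
\]
An integration by parts and \eqref{eqw} give
\[
\Rr(T,5T/2)=\int\big(\tfrac32w''+w^2-3w\big)|T|^2=-\frac12\int(w^2+3w)\,|T|^2 .
\]
The lower limit of the left-hand side of \eqref{energy} is non-negative. Therefore
\[
0\le\frac94\int w\,(w-2)\,|T|^2 .
\]
Since $0<w<3/2$, we get $T=0$, and then $Z_\infty=0$. This is a contradiction.

\smallskip\noindent{\it Step 4. Isobaric modes: $\omega=0$.}
Now $P$ is constant, and $U=0$ because it is constant and odd. We eliminate $cU'$ between \eqref{L1} and \eqref{L3} before passing to the limit.

If $|\lambda|\to\infty$, we find $3T/2+V=0$. Then $V=-3P/5$ is constant, and \eqref{constr} gives $Z_\infty=0$.

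Otherwise $\lambda\to\lambda_\infty$ with $\re\lambda_\infty\ge0$, and $\lambda_\infty w^2(3T/2+V)=3\JJ(T,P)$. By \eqref{defY} and \eqref{constr},
\[
\lambda_\infty\,(5wY+4Pw^2)=-3\Aa Y,\qquad2\int wY+P\int w^2=0 .
\]
For $j\ge1$ we have $\int w^2\phi_j=0$, and so $(5\lambda_\infty+3\beta_j)\int wY\phi_j=0$. Since $\beta_j>0$, it follows that $Y=y_0w$ for a constant $y_0$. The two relations become $P=-2y_0$ and $(\lambda_\infty+1)y_0=0$. Hence $y_0=0$, and again $Z_\infty=0$.
\end{proof}

\section{Expansion in the elastic limit $\alpha\to1$}\label{sec:exp}

For a smooth field $\mm=\mm(x)$, the first Chapman--Enskog correction is
\begin{equation}\label{CE}
\sG[\mm]:=\sL_\mm^{-1}\,\Pi_\mm^\perp\,(v_1\partial_xM_\mm).
\end{equation}
Since $p$ is constant, $v_1\partial_xM$ has zero mass, momentum and energy. Thus $\sG[\bar\mm]=\sL^{-1}(v_1\partial_xM)$.

\begin{prop}\label{prop:app}
There are real symmetric functions $G^{(j)}\in C^\infty(\R/2L\Z;\Ss)$, with $G^{(0)}=M$ and $G^{(1)}=\sG[\bar\mm]$, such that $G^{\rm app}:=\sum_{j=0}^9\eps^jG^{(j)}$ satisfies
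\[
\mass(G^{\rm app})=1,\qquad\|\NN_\eps(G^{\rm app})\|_E\le C\eps^{10}.
\]
If $L<L_c$, they do not depend on $x$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:app}]
By Lemma~\ref{lem:Q}\,(iii), $Q_\alpha$ has a Taylor expansion in powers of $\eps^2$ on $\Ss\times\Ss$. So $\NN_\eps$ acts on formal power series in $\eps$ with coefficients in $C^\infty(\R/2L\Z;\Ss)$. It suffices to find a formal solution of mass $1$. Taylor's formula then bounds the residual of its truncation.

\smallskip\noindent{\it Step 1. The equation transversal to the kernel.}
Let $\mm=(\tilde\rho,0,\tilde\theta)$ be any smooth even field with $\tilde\rho,\tilde\theta>0$. We look for $h=\sum_{j\ge1}\eps^jh_j$ with
\[
\Pi_\mm h_j=0,\qquad\Pi_\mm^\perp\,\NN_\eps(M_\mm+h)=0 .
\]
The coefficient of $\eps^j$ expresses $\sL_\mm h_j$ in terms of $M_\mm,h_1,\dots,h_{j-1}$. By Corollary~\ref{cor:smooth} there is a unique solution. We have $h_1=\sG[\mm]$, and $h_j(x)$ is a smooth $\Ss$-valued function of finitely many derivatives of $\mm$ at $x$.

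By uniqueness, $h_j$ is symmetric. The equation is also invariant under $(\eps,v_1)\mapsto(-\eps,-v_1)$, so $h_j$ has parity $(-1)^j$ in $v_1$.

\smallskip\noindent{\it Step 2. The equation along the kernel.}
The moments of $\NN_\eps(M_\mm+h)$ against $1,v_2,v_3$ vanish. Its moments against $v_1$ and $|v|^2/2$ are
\[
-\eps\,\partial_x\Big(\tilde\rho\tilde\theta+\int v_1^2h\Big),\qquad
-\eps\,\partial_x\int v_1\frac{|v|^2}2h+3\eps^2\tilde\rho\tilde\theta-\eps^2D(M_\mm+h,M_\mm+h).
\]
We divide them by $-\eps$ and $\eps^2$. By the parity of $h_j$ and by \eqref{DMM}, \eqref{flux}, they vanish if and only if
\[
\sum_{j\ge0}\eps^{2j}\FF_j(\tilde\rho,\tilde\theta)=0,\qquad\FF_0(\tilde\rho,\tilde\theta)=\big((\tilde\rho\tilde\theta)_x,\ \HH(\tilde\rho,\tilde\theta)\big).
\]
Each $\FF_j$ is a smooth nonlinear differential operator whose first component is odd and whose second is even.

We now substitute $(\tilde\rho,\tilde\theta)=(\rho,\theta)+\sum_{j\ge1}\eps^{2j}(n_j,\vartheta_j)$. The term of order $0$ vanishes by \eqref{limit}. The term of order $2j$ prescribes $D\FF_0(n_j,\vartheta_j)$ in terms of the previous coefficients. Lemma~\ref{lem:steady} solves this equation with $\int n_j=0$. Expanding $M_\mm+h$ in powers of $\eps$ gives the $G^{(j)}$. If $w\equiv1$, every step produces functions independent of $x$.
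\end{proof}

\section{Spectral study of the linearized problem}\label{sec:spec}

\subsection{The result on the resolvent and the semigroup}

On $E$ we consider the operator
\[
\LL_\eps f:=2Q_\alpha(G^{\rm app},f)-\TT_\eps f-\mass(f)\,M,
\]
with domain $\{f\in E_1;\ \TT_\eps f\in E\}$. The last term vanishes on perturbations of zero mass. It is there only to remove the eigenvalue $0$ due to mass conservation. With $\gamma$ as in Proposition~\ref{prop:fluid}, we set, for functions of time,
\[
\|f\|_*:=\sup_{s\ge0}\,e^{\gamma\eps^2s}\|f(s)\|_E+\int_0^\infty e^{\gamma\eps^2s}\|f(s)\|_{E_1}\,ds .
\]

\begin{theo}\label{th:lin}
The operator $\LL_\eps$ generates a $C_0$-semigroup on $E$, and the following holds.
\begin{itemize}
\item[(i)] The half-plane $\re z\ge-2\gamma\eps^2$ lies in the resolvent set, and on it
\[
\|(z-\LL_\eps)^{-1}\|_{E\to E_1}\le C\eps^{-4}.
\]
\item[(ii)] For $f\in E$ we have $\|e^{s\LL_\eps}f\|_*\le C\eps^{-5}\|f\|_E$.
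\end{itemize}
\end{theo}

The proof uses the splitting $\LL_\eps=\BB_\eps+\Phi\Psi$ of Lemma~\ref{lem:split}, which gives the generation property at once.

It also uses auxiliary norms. We write $f=\sum_kf_k(v)\,e_k$, with $e_k=e^{ik\cdot(x,y)}$ and $k\in\frac\pi L\Z\times(\frac\pi b\Z)^2$, and we put
\[
[f]_{j,r}^2=\sum_k\la k\ra^{2j}\,\|f_k\|^2_{L^1_r},\qquad j=0,1,2 .
\]
By Minkowski's inequality, $[f]_{2,q}\le C\|f\|_E$ and $[f]_{2,q+1}\le C\|f\|_{E_1}$. If $|\psi|\le\la v\ra^r$, then $\|\int f\psi\,dv\|_{H^j}\le C[f]_{j,r}$.

Suppose that $\mathsf a(x,k):L^1_r\to L^1_{r'}$ are operators, periodic in $x$, whose $x$-derivatives of order at most $4$ have norm at most $A$, uniformly in $k$. Then
\begin{equation}\label{young}
\Big[\sum_k\mathsf a(x,k)f_k\,e_k\Big]_{j,r'}\le CA\,[f]_{j,r},\qquad j=0,1,2 .
\end{equation}
Indeed the $l$-th Fourier coefficient of $\mathsf a(\cdot,k)$ has norm at most $CA\la l\ra^{-4}$, and Young's convolution inequality applies. We use \eqref{young} without further mention for operators that depend smoothly on $x$.

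\subsection{Proof of the resolvent estimate}

Let $\re z\ge-2\gamma\eps^2$ and $(z-\LL_\eps)f=S$. We prove that
\begin{equation}\label{apriori}
\|f\|_{E_1}\le C\eps^{-4}\,\|S\|_E .
\end{equation}
This implies (i). Indeed the half-plane is connected and meets the resolvent set, and the resolvent norm blows up at any boundary point of the resolvent set.

\medskip\noindent{\it Step 1. Reductions.}
We have $(z+1)\mass(f)=\mass(S)$. Replacing $f$ by $f-\mass(f)M$ thus changes $f$ in $E_1$, and $S$ in $E$, by $O(\|S\|_E)$. So we may assume that $\mass(f)=\mass(S)=0$.

Next, $(z-\BB_\eps)f=S+\Phi\Psi f$. By Lemma~\ref{lem:split},
\[
\|f\|_{E_1}\le C\big(\|S\|_E+[f]_{2,q+1}\big).
\]
It remains to show that $[f]_{2,q+1}\le C\eps^{-4}\|S\|_E$.

\medskip\noindent{\it Step 2. Concentration at low frequencies.}
Let $0<\delta<\min(1,\pi/b)$. It will be fixed in Step 5. Constants that depend on it are written $C_\delta$, and $\eps\le\delta$ is small in terms of $\delta$.

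Put $\xi_k=(\eps k_1,k_2,k_3)$ and $\mathsf C(x)=2Q_\alpha(M(x),\cdot)=\sum_l\mathsf C_l\,e^{ilx}$. The frozen operator is
\begin{equation}\label{deft}
\st(x,\xi)=z+i\,\xi\cdot v+\eps^2\dv(v\,\cdot)-\mathsf C(x).
\end{equation}
The equation reads
\[
\sum_k\st(x,\xi_k)f_k\,e_k=\tilde S,\qquad\tilde S:=S+2Q_\alpha(G^{\rm app}-M,f),
\]
and $[\tilde S]_{2,q}\le C(\|S\|_E+\eps[f]_{2,q+1})$.

Let $\chi_0$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1,\infty)$. Define
\[
\chi(\xi)=\chi_0\big((|z|^2+|\xi|^2)/\delta^2\big),\qquad\sr(x,\xi)=(1-\chi(\xi))\,\st(x,\xi)^{-1}.
\]
The derivatives of $\st$ in $x$ and $\xi$ are bounded from $L^1_{q+1}$ to $L^1_q$. By Lemma~\ref{lem:frozen} and the formula for the derivative of an inverse,
\[
\|\partial_x^j\partial_{\xi_1}^i\sr\|_{L^1_q\to L^1_{q+1}}\le C_\delta,\qquad j\le4,\quad i\le1 .
\]
The term $\mathsf C_le^{ilx}$ shifts the frequency $k_1$ by $l$. Therefore
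\[
\sum_k\sr(x,\xi_k)\tilde S_k\,e_k=\sum_k(1-\chi(\xi_k))f_k\,e_k-\sum_k\mathsf a(x,k)f_k\,e_k,
\]
where
\[
\mathsf a(x,k)=\sum_l\big[\sr(x,\xi_k+(\eps l,0,0))-\sr(x,\xi_k)\big]\,\mathsf C_l\,e^{ilx}.
\]
The norms of $\mathsf C_l:L^1_{q+1}\to L^1_q$ decay faster than any power of $l$. So $\mathsf a$ and its first four $x$-derivatives have norm at most $C_\delta\eps$ on $L^1_{q+1}$. We apply \eqref{young} and absorb the terms $C_\delta\eps[f]_{2,q+1}$, which gives
\[
[f]_{2,q+1}\le2\Big[\sum_k\chi(\xi_k)f_ke_k\Big]_{2,q+1}+C_\delta\|S\|_E .
\]
If $|z|\ge\delta$, the sum vanishes and we are done. Assume from now on that $|z|<\delta$. If $\chi(\xi_k)\ne0$, then $k_2=k_3=0$ and $\eps\la k\ra\le2\delta$. Let $\bar f$ and $\bar S$ be the averages of $f$ and $S$ over $y$. We have proved
\begin{equation}\label{loc}
\EE:=\eps\,[f]_{2,q+1}+\|S\|_E\le4\delta\,[\bar f]_{1,q+1}+C_\delta\|S\|_E .
\end{equation}

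\medskip\noindent{\it Step 3. The part transversal to the kernel.}
The average solves
\begin{equation}\label{eqbar}
\tilde\st\bar f+\eps v_1\partial_x\bar f=\bar S,\qquad\tilde\st:=z+\eps^2\dv(v\,\cdot)-2Q_\alpha(G^{\rm app},\cdot).
\end{equation}
If $\Pi h=0$, then $\Pi\dv(vh)=0$, and so
\[
(\st(x,0)+\Pi)h=\Pi^\perp\tilde\st h-2\Pi Q_\alpha(G^{\rm app},h)+2Q_\alpha(G^{\rm app}-M,h).
\]
The last two terms are of size $\eps^2$ and $\eps$, the first one by \eqref{defD}. Lemma~\ref{lem:frozen} with $\iota=1$ gives, with $C$ independent of $\delta$,
\begin{equation}\label{micro}
[h]_{j,q+1}\le C\,[\Pi^\perp\tilde\st h]_{j,q}\qquad\hbox{if }\Pi h=0,\quad j=0,1 .
\end{equation}

By symmetry, $\bar f$ is even in $v_2$ and in $v_3$. So it carries no transverse momentum, and $\Pi\bar f$ is the derivative of $\mm\mapsto M_\mm$ at $\bar\mm$ in an admissible direction $\nn=(n,u,\vartheta)$. The norms $\|\nn\|_{H^j}$ and $[\Pi\bar f]_{j,q+1}$ are equivalent. In particular $\eps\|\nn\|_{H^2}\le C\EE$.

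Since $\sL\Pi=0$, Lemma~\ref{lem:Q}\,(iii) gives $[\Pi^\perp\tilde\st\,\Pi\bar f]_{1,q}\le C\eps\|\nn\|_{H^1}$. Then \eqref{eqbar} and \eqref{micro} yield
\begin{equation}\label{micro1}
[\Pi^\perp\bar f]_{1,q+1}\le C\,\EE .
\end{equation}

We need one more order. Let $f^1$ be the derivative of $\mm\mapsto\sG[\mm]$ at $\bar\mm$ in the direction $\nn$. It is a linear combination of the components of $\nn$ and $\nn_x$ with coefficients in $C^\infty(\R/2L\Z;\Ss)$, and $\Pi f^1=0$. We differentiate the identity $2Q_1(M_\mm,\sG[\mm])=\Pi_\mm^\perp(v_1\partial_xM_\mm)$. The derivative of the projection does not contribute, because $\Pi_\mm(v_1\partial_xM)=0$ for every $\mm$. Hence
\begin{equation}\label{CElin}
\sL f^1+2Q_1(G^{(1)},\Pi\bar f)=\Pi^\perp(v_1\partial_x\Pi\bar f).
\end{equation}
Define $f^2$ by
\[
\bar f=\Pi\bar f+\eps f^1+f^2 .
\]
Then $\Pi f^2=0$, and $[f^2]_{1,q+1}\le C\EE$ by \eqref{micro1}. From \eqref{eqbar},
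\[
\Pi^\perp\tilde\st f^2=\Pi^\perp\bar S-\eps\,\Pi^\perp(v_1\partial_xf^2)-\Pi^\perp(\tilde\st+\eps v_1\partial_x)(\Pi\bar f+\eps f^1).
\]
We expand the last term in $\eps$ by Lemma~\ref{lem:Q}\,(iii). The terms of order $0$ vanish. By \eqref{CElin}, those of order $1$ reduce to $\eps zf^1$. The rest is $O(\eps^2\|\nn\|_{H^2})$ in the norm $[\,\cdot\,]_{0,q}$. Thus \eqref{micro} gives
\begin{equation}\label{micro2}
[f^2]_{0,q+1}\le C\,\big(\|S\|_E+\eps\,\EE+\eps\,\delta\,\|\nn\|_{H^1}\big).
\end{equation}

\medskip\noindent{\it Step 4. The part along the kernel.}
The moments of $\bar f$ against $1$, $v_1$, $|v|^2/2$ are $n$, $\rho u$, $3\dot p/2$. Differentiating \eqref{flux}, we find the fluxes
\begin{align*}
\int v_1^2\,\bar f&=\dot p-\eps\mu\sqrt\theta\,u_x+\int v_1^2f^2,\\
\int v_1\frac{|v|^2}2\bar f&=\frac52p\,u-\eps\kappa\,(\sqrt\theta\,\vartheta)_x+\int v_1\frac{|v|^2}2f^2 .
\end{align*}
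By \eqref{DMM}, $D\HH(n,\vartheta)=\kappa(\sqrt\theta\,\vartheta)_{xx}+3\dot p-2D(M,\Pi\bar f)$. The moments of \eqref{eqbar} therefore give the system \eqref{NS}, with an extra source $S_0=\int\bar S\,dv$ in the first equation and with
\begin{align*}
R_1&=\eps^{-2}\int v_1\bar S-\eps^{-1}\partial_x\int v_1^2f^2,\\
R_2&=\eps^{-2}\int\frac{|v|^2}2\bar S-\eps^{-1}\partial_x\int v_1\frac{|v|^2}2f^2-2\big[D(G^{\rm app},\bar f)-D(M,\Pi\bar f)\big].
\end{align*}

The function $S_0$ is even and has zero mean. We remove it by replacing $u$ with $u-(\eps\rho)^{-1}\int_0^xS_0$. This changes $u$ by $O(\eps^{-1}\|S\|_E)$ in $H^2$. As $|z|\le1$, it changes $R_1,R_2$ by $O(\eps^{-3}\|S\|_E)$ in $H^{-1}$. By \eqref{micro1} and \eqref{micro2}, the new remainders satisfy
\[
\|(R_1,R_2)\|_{H^{-1}}\le C\big(\EE+\delta\|\nn\|_{H^1}+\eps^{-3}\|S\|_E\big).
\]
By Proposition~\ref{prop:fluid}, $\|\nn\|_{H^1}$ obeys the same bound.

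\medskip\noindent{\it Step 5. Conclusion.}
Adding \eqref{micro1} and using \eqref{loc}, we obtain
\[
[\bar f]_{1,q+1}\le C\delta\,[\bar f]_{1,q+1}+C_\delta\,\eps^{-3}\|S\|_E,
\]
where $C$ does not depend on $\delta$. We fix $\delta$ with $C\delta\le1/2$. Then $[\bar f]_{1,q+1}\le C\eps^{-3}\|S\|_E$, and \eqref{loc} gives $[f]_{2,q+1}\le C\eps^{-4}\|S\|_E$. This proves \eqref{apriori}. \qed

\subsection{Proof of the semigroup estimate}

Let $f\in E$. The functions $\varphi(s)=\Psi e^{s\LL_\eps}f$ and $\varphi_0(s)=\Psi e^{s\BB_\eps}f$ take values in the Hilbert space $\Hh$ of Lemma~\ref{lem:split}. By \eqref{semiB},
\[
\|e^{2\gamma\eps^2s}\varphi_0\|_{L^2(\R_+;\Hh)}\le C\|f\|_E .
\]
For large $\re z$, the resolvent identity relates their Laplace transforms:
\[
\hat\varphi(z)=\hat\varphi_0(z)+\Psi(z-\LL_\eps)^{-1}\Phi\,\hat\varphi_0(z).
\]
By (i), the right-hand side belongs to the $\Hh$-valued Hardy space of the half-plane $\re z>-2\gamma\eps^2$, with norm at most $C\eps^{-4}\|f\|_E$. The Paley--Wiener theorem and the uniqueness of the Laplace transform give $\|e^{2\gamma\eps^2s}\varphi\|_{L^2(\R_+;\Hh)}\le C\eps^{-4}\|f\|_E$. By the Cauchy--Schwarz inequality,
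\[
\int_0^\infty e^{\gamma\eps^2s}\|\varphi(s)\|_\Hh\,ds\le C\eps^{-5}\|f\|_E .
\]
Point (ii) now follows from \eqref{semiB} and the formula
\[
e^{s\LL_\eps}f=e^{s\BB_\eps}f+\int_0^se^{(s-\tau)\BB_\eps}\Phi\varphi(\tau)\,d\tau .
\]
This completes the proof of Theorem~\ref{th:lin}. \qed

\section{Existence of the cooling state and convergence to it}\label{sec:nl}

\begin{proof}[Proof of Theorem \ref{th:main}]
{\it Step 1. The stationary solution.}
We look for a fixed point in $E_1$ of
\[
f\mapsto-\LL_\eps^{-1}\big[\NN_\eps(G^{\rm app})+Q_\alpha(f,f)\big].
\]
We use Proposition~\ref{prop:app}, Theorem~\ref{th:lin}\,(i) and \eqref{bilin}. They show that the image of $0$ has norm $O(\eps^6)$, and that the Lipschitz constant on the ball of radius $2\eps^5$ is $O(\eps)$. So there is a unique fixed point $f_\eps$ in this ball, and $\|f_\eps\|_{E_1}\le C\eps^6$.

The bracket has zero mass and $\mass(\LL_\eps f)=-\mass(f)$. Hence $\mass(f_\eps)=0$, and $G_\eps=G^{\rm app}+f_\eps$ solves $\NN_\eps(G_\eps)=0$. Conversely, every stationary solution of mass $1$ in $E_1$ gives a fixed point. This proves \eqref{expansion} and the local uniqueness.

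The operator $\LL_\eps$ commutes with complex conjugation and with averaging over $y$. When $L<L_c$ it also commutes with averaging over $x$. So $G_\eps$ is real and independent of $y$, and it is independent of $x$ when $L<L_c$. When $L>L_c$, its density $\rho+O(\eps^2)$ is not constant. By Lemma~\ref{lem:pos}, $G_\eps\ge0$. This proves (i).

\smallskip\noindent{\it Step 2. Stability.}
Put $f_{\rm in}=g_{\rm in}-G_\eps$. The function $g=G_\eps+f$ solves \eqref{eqg} if and only if
\[
f(s)=\Gamma f(s):=e^{s\LL_\eps}f_{\rm in}+\int_0^se^{(s-\tau)\LL_\eps}\big[2Q_\alpha(f_\eps,f)+Q_\alpha(f,f)\big](\tau)\,d\tau .
\]
Indeed both equations force $\mass(f(s))=0$. By Theorem~\ref{th:lin}\,(ii) and \eqref{bilin},
\[
\|\Gamma0\|_*\le C\eps^{-5}\|f_{\rm in}\|_E\le C\eps^6,\qquad
\|\Gamma f-\Gamma\tilde f\|_*\le C\eps^{-5}\big(\eps^6+\|f\|_*+\|\tilde f\|_*\big)\|f-\tilde f\|_* .
\]
Thus $\Gamma$ is a contraction on the set of $f\in C(\R_+;E)$ with $\|f\|_*\le3C\eps^6$. Its fixed point satisfies $\|f\|_*\le2C\eps^{-5}\|f_{\rm in}\|_E$, which gives \eqref{decay}.

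The same estimates hold on any interval $[0,s_0]$. For any other solution in the stated class, the norm on $[0,s_0]$ is continuous in $s_0$, and it cannot reach the value $3C\eps^6$. So this solution coincides with $f$. Finally $\|g(s)-M\|_E\le C\eps$, and Lemma~\ref{lem:pos} gives $g\ge0$. This proves (ii).

\smallskip\noindent{\it Step 3. Original variables.}
By \eqref{scaling}, $\int F\,dv=\int g\,dv$ and $(1+\eps^2t)^2\int F|v|^2dv=\int g|v|^2dv$. The limits in (iii) follow from \eqref{decay}, \eqref{expansion}, the identity $\Pi G^{(1)}=0$ and the embedding $H^2(\T)\subset L^\infty$. The inequalities follow from Lemma~\ref{lem:w} and $\rho=\varpi/w^2$.

\smallskip\noindent{\it Step 4. Multiplicity.}
For $1\le j\le J$, we apply (i) with $L/j>L_c$ in place of $L$. The resulting profile and its translate by $L/j$ are symmetric and $2L$-periodic. They belong to $E_1$, since the exponent $q$ can be increased at will. Point (i) with a length below $L_c$ gives a homogeneous profile. These $2J+1$ profiles have distinct limits as $\eps\to0$, which proves (iv).
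\end{proof}

Theorem~\ref{th:short} follows from (i)--(iii).

\appendix

\section{Appendix: Functional toolbox on the collision operator}

\begin{lem}\label{lem:Q}
Let $r\ge3$ and $\alpha\in[1/2,1]$.
\begin{itemize}
\item[(i)] For $g\in L^1_{r+1}$, the map $(\alpha,v_*)\mapsto Q^+_\alpha(g,\delta_{v_*})$ is continuous with values in $L^1_r$. The same holds if $g$ takes values in $H^2(\T)$.
\item[(ii)] For scalar or $H^2(\T)$-valued functions,
\begin{equation}\label{bilin}
\|Q^+_\alpha(g,h)\|_{L^1_r}+\|Q_\alpha(g,h)\|_{L^1_r}\le C_r\big(\|g\|_{L^1_r}\|h\|_{L^1_{r+1}}+\|g\|_{L^1_{r+1}}\|h\|_{L^1_r}\big).
\end{equation}
\item[(iii)] The map $(\alpha,g,h)\mapsto Q_\alpha(g,h)$ is smooth from $[1/2,1]\times\Ss\times\Ss$ to $\Ss$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:Q}]
The energy does not increase in a collision, so $\la v'\ra^r+\la v'_*\ra^r\le C_r(\la v\ra^r+\la v_*\ra^r)$.

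Fix $\sigma$ and $v_*$. The maps $v\mapsto v'$ and $v\mapsto v'_*$ have the form $v_*+a_1(v-v_*)+a_2|v-v_*|\sigma$ with $a_1\ge|a_2|>0$. Their Jacobian is $a_1^2\,(a_1+a_2\,\sigma\cdot(v-v_*)/|v-v_*|)$. So they are local diffeomorphisms off the line $v_*+\R\sigma$. If $g$ is continuous with compact support off this line, the image of $|v-v_*|g\,dv$ has a density, which depends continuously on $(\alpha,v_*)$ in $L^1_r$ near the given point. Point (i) follows by density and by dominated convergence in $\sigma$. In the vector-valued case, one approximates $g$ by finite sums of tensor products.

Point (ii) follows from \eqref{defQ}, the first inequality above and the algebra property of $H^2(\T)$.

For (iii), note that $v',v'_*$ are affine in $\alpha$. A derivative of $Q_\alpha(g,h)$ in $(\alpha,v)$ therefore puts derivatives on $\psi$ in \eqref{defQ}, multiplied by powers of $|v-v_*|\sigma-(v-v_*)$. A simultaneous translation of $v$ and $v_*$ translates $v'$ and $v'_*$ and leaves these factors unchanged. Integrating by parts in this direction moves all derivatives onto $g$ and $h$. So all derivatives of $Q_\alpha(g,h)$ are measures whose moments are bounded by Schwartz seminorms of $g$ and $h$, uniformly in $\alpha$.
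\end{proof}

We now write $2Q_\alpha(M,h)=K_\alpha h-\nu h$, where $\nu=\nu(M)$ and
\[
K_\alpha h=\int k_\alpha(v_*)\,h(v_*)\,dv_*,\quad k_\alpha=k^+_\alpha-k^-,\quad k_\alpha^+(v_*)=2Q_\alpha^+(M,\delta_{v_*}),\quad k^-(v_*)=|v-v_*|M .
\]
There is $\nu_0>0$ with $\nu\ge2\nu_0\la v\ra$, and $|\partial_x^j\nu|\le C\la v\ra$. We equip $H^2(\T)$ with the Hilbert norm $(\sum_{|j|\le2}\eta^{2|j|}\|\partial^jh\|_{L^2}^2)^{1/2}$, with $\eta>0$ so small that
\begin{equation}\label{coer}
\re\,(\nu(\cdot,v)h,h)_{H^2}\ge\nu_0\la v\ra\,\|h\|_{H^2}^2\qquad\hbox{for all }v .
\end{equation}
Let $C_*$ be such that $\|gh\|_{H^2}\le C_*\|g\|_{H^2}\|h\|_{H^2}$ and $\|h\|_{L^\infty}\le C_*\|h\|_{H^2}$. The next lemma is a form of Povzner's inequality; compare \cite{GMM}.

\begin{lem}\label{lem:kernel}
For every large enough $q$ there is $R>0$ such that, for $|v_*|\ge R$ and $\alpha$ close to $1$,
\begin{equation}\label{povz}
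C_*\big(\|k^+_\alpha(v_*)\|_{L^1_q(H^2)}+\|k^-(v_*)\|_{L^1_q(H^2)}\big)\le\frac{\nu_0}8\,\la v_*\ra^{q+1}.
\end{equation}
We fix such a $q\ge3$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
The norm of $k^-(v_*)$ is $O(\la v_*\ra)$. The norm of $k^+_\alpha(v_*)$ is at most
\[
\iint\|M(\cdot,v)\|_{H^2}\,|v-v_*|\,\big(\la v'\ra^q+\la v'_*\ra^q\big)\,d\sigma\,dv .
\]
For $\alpha=1$ and $v=0$, the ratios $|v'|^2/|v_*|^2$ and $|v'_*|^2/|v_*|^2$ are uniformly distributed on $[0,1]$. By dominated convergence, the integral divided by $\la v_*\ra^{q+1}$ tends to $\frac4{q+2}\int\|M(\cdot,v)\|_{H^2}dv$ as $(|v_*|,\alpha)\to(\infty,1)$. This limit is small for large $q$.
\end{proof}

\begin{lem}\label{lem:split}
There are a Hilbert space $\Hh$ and bounded operators $\Psi:E\to\Hh$ and $\Phi:\Hh\to E$, independent of $\eps$, with $\|\Psi f\|_\Hh\le C[f]_{2,q}$, such that $\BB_\eps=\LL_\eps-\Phi\Psi$ generates a $C_0$-semigroup on $E$ and
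\begin{equation}\label{semiB}
\sup_{s\ge0}e^{\nu_0s/4}\|e^{s\BB_\eps}f\|_E+\int_0^\infty e^{\nu_0s/4}\|e^{s\BB_\eps}f\|_{E_1}\,ds\le C\|f\|_E .
\end{equation}
In particular $\|(z-\BB_\eps)^{-1}\|_{E\to E_1}\le C$ for $\re z\ge-\nu_0/4$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:split}]
Divide $[-R,R]^3$ into equal cubes $C_1,\dots,C_N$ with centres $v^1,\dots,v^N$. By Lemma~\ref{lem:Q}\,(i), we can take them so small that $C_*\|k_\alpha(v_*)-k_1(v^i)\|_{L^1_q(H^2)}\le\nu_0/8$ for $v_*\in C_i$ and $\alpha$ close to $1$. Set
\[
\Psi f=\Big(\mass(f),\int_{C_1}f\,dv,\dots,\int_{C_N}f\,dv\Big),\qquad\Phi(\varphi^0,\dots,\varphi^N)=-\varphi^0M+\sum_{i=1}^N\varphi^i\,k_1(v^i).
\]
Let $\Hh$ be the closure of $\Psi E$ in $\mathbb C\times H^2(\T)^N$. The family of cubes is invariant under the reflections, so $\Phi\Hh\subset E$.

By \eqref{povz} and \eqref{bilin}, $\BB_\eps=-\TT_\eps-\nu+\mathcal P$ with
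\[
\|\mathcal P\|_{E_1\to E}\le\nu_0/8+C\eps\le\nu_0/4 .
\]
The semigroup of $-\TT_\eps-\nu$ is given by characteristics. Translations are isometries of $H^2(\T)$. So by \eqref{coer}, its trajectories satisfy
\[
\frac d{ds}\|f\|_E\le-(\nu_0-q\eps^2)\|f\|_{E_1}\le-\frac34\nu_0\|f\|_{E_1}.
\]
Along them, $\int_0^\infty\|\mathcal Pf(s)\|_E\,ds\le\|f(0)\|_E/3$. The Miyadera--Voigt theorem \cite{Voigt} states that a relatively bounded perturbation which satisfies such a bound with a constant less than $1$ yields a generator with the same domain. For the perturbed semigroup, $\frac d{ds}\|f\|_E\le-\frac12\nu_0\|f\|_{E_1}$, and \eqref{semiB} follows.
\end{proof}

We recall two classical facts on elastic hard spheres, see \cite[Chapter 7]{CIP} and \cite[Chapter 3]{Gla}. First, $\sL$ is self-adjoint and non-positive in $L^2(M^{-1})$, and its kernel is the range of $\Pi$. Second, the kernel $\tilde k(v,v_*)=M(v)^{-1/2}\,k_1(v_*)(v)\,M(v_*)^{1/2}$ obeys Grad's estimates
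\begin{equation}\label{grad}
\int|\tilde k(v,v_*)|\,dv\le C\la v_*\ra^{-1},\qquad\int|\tilde k(v,v_*)|^2\,dv\le C .
\end{equation}

\begin{lem}\label{lem:frozen}
Consider the operator $\st(x,\xi)$ of \eqref{deft} on the domain $\{h\in L^1_{q+1};\ \eps^2\dv(vh)\in L^1_q\}$. For each $\delta>0$ there are $\eps_\delta,C_\delta>0$ with the following property. Let $0\le\eps\le\eps_\delta$, $\re z\ge-\eps^2$, $x\in\R$ and $\xi\in\R^3$. Assume either that $\iota=1$, or that $\iota=0$ and $|z|+|\xi|\ge\delta/2$. Then $\st(x,\xi)+\iota\Pi$ is a bijection onto $L^1_q$, and
\[
\|(\st(x,\xi)+\iota\Pi)^{-1}\|_{L^1_q\to L^1_{q+1}}\le C_\delta .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:frozen}]
{\it Step 1. Reduction to an a priori bound.}
The equation
\begin{equation}\label{t0}
\big(z+i\xi\cdot v+\eps^2\dv(v\,\cdot)+\nu\big)h=g
\end{equation}
is solved by characteristics. Its solution satisfies
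\begin{equation}\label{kato}
\eps^2\dv(v|h|)+(\re z+\nu)|h|\le|g|,\qquad|h(v)|\le\int_0^\infty e^{-(\nu_0+3\eps^2)\tau}\,|g(e^{-\eps^2\tau}v)|\,d\tau .
\end{equation}
The first inequality gives $\nu_0\|h\|_{L^1_{q+1}}\le\|g\|_{L^1_q}$.

By \eqref{povz}, the part $|v_*|>R$ of $K_\alpha$ has norm at most $\nu_0/8$ from $L^1_{q+1}$ to $L^1_q$. By Lemma~\ref{lem:Q}\,(i), for every $R'$,
\begin{equation}\label{comp}
\{k_\alpha(v_*)(x,\cdot);\ |v_*|\le R',\ x\in\R,\ \alpha\in[1/2,1]\}\quad\hbox{is compact in }L^1_q .
\end{equation}
Hence the part $|v_*|\le R$ of $K_\alpha$ is compact, and so is $\Pi$. By the Fredholm alternative, it suffices to prove the bound as an a priori estimate.

If it fails, there are $\eps_n\to0$, $x_n\to x$, parameters $z_n,\xi_n$ as in the statement, and functions $h_n$ with $\|h_n\|_{L^1_{q+1}}=1$, which solve \eqref{t0} with
\[
g_n=K_{\alpha_n}h_n-\iota\Pi h_n+o(1)\quad\hbox{in }L^1_q .
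\]

\smallskip\noindent{\it Step 2. Compactness.}
We integrate the first inequality of \eqref{kato} against $\la v\ra^q\,\varphi(v/\varrho)$, where $\varphi$ is a smooth cutoff equal to $0$ on $|v|\le1$ and to $1$ on $|v|\ge2$. By \eqref{povz} and \eqref{comp}, for $R'\ge R$,
\[
2\nu_0\int_{|v|\ge2\varrho}|h_n|\la v\ra^{q+1}\le\frac{\nu_0}8\int_{|v|\ge R'}|h_n|\la v\ra^{q+1}+\omega_{R'}(\varrho)+o(1),
\]
where $\omega_{R'}(\varrho)\to0$ as $\varrho\to\infty$. We let $n$, then $\varrho$, then $R'$ tend to infinity. This shows that $(h_n)$ is tight in $L^1_{q+1}$.

By \eqref{povz} and \eqref{comp} again, a subsequence of $(g_n)$ converges in $L^1_q$ to some $g$. By the second inequality of \eqref{kato}, $|h_n|$ is then dominated by a sequence which converges in $L^1$. So a subsequence of $(h_n)$ converges weakly in $L^1_{q+1}$ to some $h$, and $g=K_1h-\iota\Pi h$. Since $\|g\|_{L^1_q}\ge\nu_0$, we have $h\neq0$.

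Suppose that $|z_n|+|\xi_n|\to\infty$. Dividing the equation by this quantity and passing to the limit in distributions gives $(z'+i\xi'\cdot v)h=0$ with $(z',\xi')\ne0$. This forces $h=0$. So we may assume that $(z_n,\xi_n)\to(z,\xi)$, and
\begin{equation}\label{eig}
(z+i\xi\cdot v-\sL+\iota\Pi)\,h=0,\qquad\re z\ge0 .
\end{equation}

\smallskip\noindent{\it Step 3. The limit problem.}
By \eqref{eig},
\begin{equation}\label{dom}
\nu|h|\le\int|k_1(v_*)|\,|h(v_*)|\,dv_*+|\Pi h| .
\end{equation}
We write this as $|h|\le\mathcal K|h|+h_0$, where $\mathcal K$ has kernel $\nu^{-1}|k_1(v_*)|\mathbf 1_{|v_*|\ge R'}$. By \eqref{grad}, $h_0\in L^1(M^{-1/2})$. For large $R'$, the positive operator $\mathcal K$ is a strict contraction on $L^1_{q+1}$ by \eqref{povz}, and on $L^1(M^{-1/2})$ by \eqref{grad}. Therefore
\[
|h|\le\sum_{j\ge0}\mathcal K^jh_0\in L^1(M^{-1/2}).
\]
Then \eqref{dom} and the second bound of \eqref{grad} give $\nu h\in L^2(M^{-1})$.

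We can now take the real part of the scalar product of \eqref{eig} with $h$ in $L^2(M^{-1})$. We get $h=\Pi h$ and $\iota\Pi h=0$. If $\iota=1$, then $h=0$. If $\iota=0$, then $(z+i\xi\cdot v)h=0$ with $(z,\xi)\ne0$, and again $h=0$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:smooth}
The map $(\mm,h)\mapsto\sL_\mm^{-1}\Pi_\mm^\perp h$ is well defined and smooth, for $h\in\Ss$, with values in $\Ss$.
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
In this proof we allow any mean velocity in $\R^3$. Lemma~\ref{lem:frozen} with $\eps=z=0$, $\xi=0$ and $\iota=1$ holds for every large $q$. Since $\sL\Pi=\Pi\sL=0$, it shows that $\sL$ is invertible from $L^1_{q+1}\cap\ker\Pi$ to $L^1_q\cap\ker\Pi$. By scaling and translation this holds for every Maxwellian.

Thus $\sL_\mm-\Pi_\mm:L^1_{q+1}\to L^1_q$ is invertible. It depends smoothly on $\mm$ by \eqref{bilin}, and so does its inverse. Translating $(\sL_\mm-\Pi_\mm)^{-1}h$ in $v$ amounts to translating $h$ and the mean velocity. So all its derivatives in $(v,\mm)$ belong to every $L^1_q$, with norms controlled by Schwartz seminorms of $h$.
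\end{proof}

\section{Appendix: Moments of Gaussians and fluxes}

In this appendix $\mm=(\rho,u,\theta)$ is an arbitrary smooth field. The difference of two independent velocities of temperature $\theta$ is Gaussian with covariance $2\theta\,\mathrm{Id}$, and its third absolute moment is $32\,\theta^{3/2}/\sqrt\pi$. Hence
\begin{equation}\label{DMM}
D(M_\mm,M_\mm)=c_0\,\rho^2\theta^{3/2},\qquad c_0=2/\sqrt\pi .
\end{equation}

Let $M_0$ and $\sL_0$ correspond to $\mm=(1,0,1)$. Put $A(v)=v_1^2-|v|^2/3$, $B(v)=v_1(|v|^2-5)/2$ and
\begin{equation}\label{defkappa}
\mu=-\int A\,\sL_0^{-1}(AM_0)\,dv>0,\qquad\kappa=-\int B\,\sL_0^{-1}(BM_0)\,dv>0 .
\end{equation}
With $\tilde v=(v-(u,0,0))/\sqrt\theta$, a direct computation gives
\[
\Pi_\mm^\perp(v_1\partial_xM_\mm)=M_\mm\,\big[A(\tilde v)\,u_x+B(\tilde v)\,\theta_x/\sqrt\theta\,\big].
\]
In the variable $\tilde v$, the operator $\sL_\mm$ is $\rho\sqrt\theta\,\sL_0$. Since $A$ is even and $B$ is odd, we obtain the laws of Newton and Fourier:
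\begin{equation}\label{flux}
\int v_1^2\,\sG[\mm]\,dv=-\mu\sqrt\theta\,u_x,\qquad\int v_1\frac{|v|^2}2\,\sG[\mm]\,dv=-\kappa\sqrt\theta\,\theta_x-\mu\sqrt\theta\,u\,u_x .
\end{equation}

\section{Appendix: Non-negativity near a local Maxwellian}

A profile obtained by a fixed point argument has no sign a priori. We estimate its negative part, in the spirit of the argument of Arkeryd and Nouri \cite{AN} for elastic steady flows.

\begin{lem}\label{lem:pos}
Let $C_1>0$, and let $\eps$ be small in terms of $C_1$. Let $g\in C(\R_+;E)\cap L^1_{\rm loc}(\R_+;E_1)$ be a real solution of \eqref{eqg} with $\sup_s\|g(s)-M\|_E\le C_1\eps$. Assume either that $g(0)\ge0$, or that $g$ is stationary and $\|g-M\|_{E_1}\le C_1\eps$. Then $g\ge0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:pos}]
Write $g=g_+-g_-$. We have $-Q^+_\alpha(g,g)\le2Q_\alpha^+(g_+,g_-)$ and $g_+\le M+|g-M|$. The chain rule along characteristics gives
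\[
\partial_sg_-+\TT_\eps g_-+\nu(g)\,g_-\le\mathbf 1_{g<0}\int k^+_\alpha(v_*)\,g_-(v_*)\,dv_*+2Q^+_\alpha(|g-M|,g_-).
\]
Moreover $\nu(g)\ge(2\nu_0-C\eps)\la v\ra$.

At each point $(s,x,y)$ we have $\int_{g<0}M\,dv\le\int|g-M|\,dv\le C\eps$. So the set $\{v;\ g<0\}$ has measure $O(\eps)$ in every fixed ball. The compactness \eqref{comp} also holds for $k^+_\alpha$. Hence, for small $\eps$ and $|v_*|\le R$,
\[
\int_{g<0}k^+_\alpha(v_*)\,\la v\ra^q\,dv\le\frac{\nu_0}8\,\la v_*\ra^{q+1}.
\]
For $|v_*|\ge R$ the same bound follows from \eqref{povz}.

Let $N_r(s)=\int_\T\int g_-\la v\ra^r$. We integrate the differential inequality against $\la v\ra^q$. Using \eqref{bilin} at each point of $\T$, and absorbing the terms $C\eps N_{q+1}$, we obtain
\[
\frac d{ds}N_q+\nu_0\,N_{q+1}\le C\,\|g-M\|_{E_1}\,N_q .
\]
In the first case, Gronwall's lemma gives $N_q\equiv0$. In the second case, $\nu_0N_{q+1}\le C\eps N_q$, and so $N_q=0$.
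\end{proof}

\end{document}
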